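\documentclass[10pt,reqno]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\arabic*)}

\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\HH{\mathcal{H}}
\def\LL{\mathcal{L}}
\def\T{\mathcal{T}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\cS{\mathcal{S}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\eps{\varepsilon}
\def\op{\mathrm{op}}
\def\St{\mathrm{St}}
\def\Sch{\mathrm{Sch}}
\def\Sal{\mathrm{Sal}}
\def\Fun{\operatorname{Fun}}
\def\Hom{\operatorname{Hom}}
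\DeclareMathOperator*{\colim}{colim}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Convex descent and the Fourier transform for perverse schobers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Perverse schobers on a complexified real hyperplane arrangement are defined by categorifying the linear algebra data that classify perverse sheaves. We show that they admit the basic operations of sheaf theory, for every such arrangement and in every dimension. Their sections over a convex set form a Fukaya category, which is glued from categories of vanishing cycles as in stratified Morse theory. They have direct images, microlocalizations and an invertible Fourier--Sato transform. They form a constructible sheaf of $\infty$-categories on the complex space, and every local system of stable categories on the complement of the arrangement extends to a schober. The main tool is a descent theorem for convex sets, which turns questions about schobers into questions about ordinary cellular cosheaves with stable coefficients.
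\end{abstract}

\tableofcontents

\section{Introduction}

Perverse schobers were proposed by Kapranov and Schechtman \cite{KS14} as analogues of perverse sheaves in which vector spaces are replaced by stable categories, with the aim of using them as coefficients for Fukaya categories. No derived category is known in which such objects would form a heart. The existing definitions therefore start from a description of perverse sheaves by linear algebra data and categorify these data. Dyckerhoff, Heine, Schneider and Tolmachov \cite{DHST} have traced several such descriptions to a common origin: one takes sections with support in the leaves of a totally real foliation and reassembles them by lax descent.

A definition obtained in this way comes without the operations that make perverse sheaves useful. In dimension one some of them have been supplied, notably global sections \cite{Chr} and the Fourier transform \cite{KSS}. In higher dimensions there are definitions for real hyperplane arrangements \cite{BKS,SVdB}, for coordinate hyperplanes \cite{CDW,GHM} and for symmetric products \cite{DW}. Okitani \cite{Oki} has proposed a microlocal definition, and has proved its invariance under the Radon transform for the plane curves $y^m=x^n$, at the level of objects. For perverse \emph{sheaves} on a real arrangement, Finkelberg, Kapranov and Schechtman \cite{FKS} express vanishing cycles and the Fourier--Sato transform through the linear algebra data of \cite{KS16}. Their formulas produce data of the same kind because the operations are already known to preserve perversity. This argument has no counterpart for schobers.

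In this paper we construct Fukaya categories, direct images, microlocalization and the Fourier--Sato transform for schobers on an arbitrary real arrangement. We also prove that these schobers are local objects on the complex space and that every local system of categories on the open stratum comes from one. We are not aware of earlier general results of this kind beyond dimension one and the coordinate arrangement.

The method depends on convexity. It does not cover nonlinear stratifications or arrangements without real equations. The term Fukaya category is used in its topological sense, for sections of a sheaf of categories on a Lagrangian skeleton, and no comparison with Floer theory is made.

\subsection{Basic notation}

All categories are $\infty$-categories, and $\St$ is the category of small stable categories and exact functors. Subcategories of a stable category are full, stable and closed under equivalence, and $\Hom$ denotes the mapping spectrum. Standard facts on admissible subcategories and posets are collected in Appendix~\ref{app} and quoted as (A1), (P1), and so on.

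Let $V$ be a finite-dimensional real affine space with vector space $\vec V$, and let $\HH$ be a finite set of hyperplanes $H=\{\ell_H=0\}$. The relatively open \emph{faces} of $\HH$ form a poset $\C$, with $A\le B$ if $A\subset\overline B$. Open faces are \emph{chambers}. Nonempty intersections of hyperplanes, including $V$, are \emph{flats}. The sign of $\ell_H$ on $A$ is $A_H\in\{0,+,-\}$. An object that depends only on the face of a point will be indexed by either the point or the face.

The letter $\eps$ denotes a sufficiently small positive number. We put
\[
 a\circ c=a+\eps(c-a).
\]
If $a\in A$ and $c\in C$, the face of $a\circ c$ is the \emph{Tits product} $A\circ C$. Its sign at $H$ is $A_H$ if $A_H\ne0$, and $C_H$ otherwise. For a convex set $K$, we write $\C_K$ for the poset of faces meeting $K$. A \emph{region} is a nonempty finite intersection of open half-spaces, possibly $V$ itself.

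\subsection{Schobers on an arrangement}

\begin{defi}\label{def:schober}
A \emph{conic schober} on a real vector space is a stable category $\E$ with admissible subcategories $\E_v$, indexed by vectors and constant on the faces of a central arrangement, such that $\E_0=\E$ and
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\E_{u\circ v}\subset\E_u$ and $P_u(\E_v)\subset\E_{u\circ v}$, where $P_u$ is the coreflection onto $\E_u$,
\item\label{S2} $\E_v^{\perp}={}^{\perp}\E_{-v}$.
\end{enumerate}
A \emph{schober} on a region $U\subset V$ is a functor $\E:\C_U^{\op}\to\St$ with fully faithful transition functors such that, for every $a\in U$, the \emph{germ} $(\E_{a+\eps v}\subset\E_a)_{v\in\vec V}$ is a conic schober.
\end{defi}

The notion itself is not new. These are the $\HH$-schobers of Bondal, Kapranov and Schechtman \cite{BKS} in which opposite faces form mutation spherical pairs in the sense of \v Spenko and Van den Bergh \cite{SVdB} (see Remark~\ref{rem:BKS}). The schobers attached to quasi-symmetric representations in \cite[\S5]{SVdB} are examples, on every bounded region. On the line, a conic schober is a $4$-periodic semiorthogonal decomposition, which amounts to a spherical functor \cite{HLS,DKSS}.

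The right adjoints $\gamma:\E_A\to\E_B$ of the inclusions, for $A\le B$, form a functor $\C_U\to\St$. This is a constructible sheaf of categories on the totally real leaf $U$ of the tube $U+i\vec V$. A \emph{morphism} of schobers is a map of these sheaves that preserves the subcategories $\E_B\subset\E_A$. We denote the resulting category by $\Sch(U,\HH)$. Since the axioms are pointwise, a schober remains one when $\HH$ is enlarged.

\subsection{The main results}

For a convex set $K\subset U$, a point $a\in U$ and a covector $\xi\in\vec V^*$, define the \emph{Fukaya category} and the category of \emph{vanishing cycles} by
\[
 \Gamma(K,\E)=\lim_{A\in\C_K}\E_A,\qquad
 \Phi_{a,\xi}=\{x\in\E_a\mid P_{a+\eps v}\,x=0\text{ whenever }\xi(v)<0\}.
\]

\begin{main}[Fukaya categories]\label{A}
Let $\E$ be a schober on a region $U$.
\begin{enumerate}
\item The category $\Gamma(K,\E)$ is also the colimit of the $\E_A$, $A\in\C_K$, along the inclusions. It embeds into $\Gamma(U,\E)$ as an admissible subcategory.
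\item Every smooth strictly convex function $\varphi$ on $U$ with compact sublevel sets yields a semiorthogonal decomposition of $\Gamma(U,\E)$. Its components are the categories $\Phi_{p,d\varphi_p}$, where $p$ runs over the critical points of $\varphi$ on the faces.
\end{enumerate}
\end{main}

\begin{main}[Operations]\label{B}
Let $\E$ be a schober on $V$.
\begin{enumerate}
\item For an affine map $p:V\to W$, the categories $(p_*\E)_w=\Gamma(p^{-1}(w),\E)$ form a schober on $W$. This construction is compatible with composition and satisfies base change.
\item If $\E$ is conic, the categories $\E^\vee_\xi=\Phi_{0,\xi}$ form a conic schober on $V^*$, and $\E^{\vee\vee}_v=\E_{-v}$.
\item For an affine subspace $Z\subset V$, the categories $\Phi_{a,\xi}$ form a schober on the conormal bundle of $Z$.
\end{enumerate}
\end{main}

The direct image is formed along the real fibres. It is the analogue of cohomology with support in the real part of a complex fibre, which differs from the full cohomology of that fibre.

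\begin{main}[The complex space]\label{C}
\leavevmode
\begin{enumerate}
\item There is a sheaf of categories on $V_\CC$, constructible for the stratification by complex flats, whose sections over the tube $U+i\vec V$ are $\Sch(U,\HH)$.
\item Every schober on $V$ restricts to a local system of stable categories on $V_\CC\setminus\bigcup_H H_\CC$, and every such local system arises in this way.
\end{enumerate}
\end{main}

For one point in $\CC$, the last assertion is Segal's theorem that all autoequivalences are spherical twists \cite{Seg}. Theorems~\ref{B} and~\ref{C} together give a categorical Gauss--Manin connection (Corollary~\ref{cor:GM}).

\subsection{The method in brief}

In a conic schober, an object $x$ defines a cellular cosheaf $A\mapsto P_Ax$ with values in the stable category $\E$ itself. The sections of this cosheaf over a convex set $K$ turn out to be the coreflection of $x$ onto the subcategory generated by the $\E_a$ with $a\in K$. We call this \emph{convex descent}. It reduces statements about diagrams of categories to statements about diagrams of objects. For example, Fourier inversion for schobers becomes ordinary Fourier inversion for these cosheaves. As in \cite{DHST}, all coherence is encoded by universal arrows inside one stable category.

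\subsection{An example: three lines}

A chamber $D$ lies \emph{between} chambers $C$ and $E$ if $D_H\in\{C_H,E_H\}$ for all $H$. Over a field, let $\Lambda$ be the algebra with basis $e_{CD}$, indexed by pairs of chambers, in which $e_{CD}e_{DE}=e_{CE}$ if $D$ lies between $C$ and $E$, and all other products vanish. Related algebras occur in \cite{BLPW,EM}. Let $\E_A\subset\operatorname{Perf}(\Lambda)$ be generated by the projective modules of the chambers $C\ge A$. This is a schober by Lemma~\ref{lem:chambers}.

For three lines through the origin of $\RR^2$, the Grothendieck group of $\operatorname{Perf}(\Lambda)$ has rank $6$. Theorem~\ref{A} splits the category into five pieces, of ranks $1,1,1,1,2$. The last piece consists of the perfect complexes supported on two adjacent chambers. There are six subcategories of this kind, and by Theorem~\ref{B} they are the generic stalks of a schober on the dual plane. In particular, the pure braid group on three strands acts on each of them. This is a categorical version of the integral that turns a local system of rank one into a hypergeometric local system of rank two.

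\section{Descent for convex sets}\label{sec:descent}

In this section we draw the consequences of \ref{S1}, first without assuming \ref{S2}.

\subsection{Convex systems}

\begin{defi}
Let $K\subset V$ be convex and let $\X$ be stable. A \emph{convex system} on $K$ is a family of right admissible subcategories $\X_a\subset\X$, $a\in K$, constant on faces, whose coreflections $P_a$ satisfy
\[
 \X_{a\circ c}\subset\X_a,\qquad P_a(\X_c)\subset\X_{a\circ c}.
\]
For $K'\subset K$, we write $\X\gen{K'}$ for the smallest subcategory containing all $\X_a$ with $a\in K'$.
\end{defi}

If $A\le B$, then $A\circ B=B$, so that $\X_B\subset\X_A$ and $P_BP_A\simeq P_B$.

\begin{lem}\label{lem:collinear}
If $b$ lies on the segment $[c,a]\subset K$ and $x\in\X_c$, then $P_aP_bx\to P_ax$ is an equivalence. In particular, $P_bx=0$ implies $P_ax=0$.
\end{lem}
\begin{proof}
Let $y$ be the cofibre of $P_bx\to x$, so that $P_by=0$. We move a point $t$ from $b$ to $a$, through finitely many faces. If $P_ty=0$, then $P_{t\circ a}y=0$, because $\X_{t\circ a}\subset\X_t$. For $t\ne b$, the points $t\circ b$ and $t\circ c$ lie in the same face. Hence both $P_tP_bx$ and $P_tx$ lie in $\X_{t\circ b}$, and $P_ty\simeq P_{t\circ b}y$. Vanishing therefore passes from $t$ to the points just after $t$, and from the points just before $t$ to $t$. Thus $P_ay=0$.
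\end{proof}

Applied to objects of $\X_a$ and the point $a\circ c\in[a,c]$, the lemma gives
\begin{equation}\label{eq:dualS1}
 P_cP_{a\circ c}\simeq P_cP_a .
\end{equation}

\begin{lem}\label{lem:op}
If all members of a convex system are admissible, then the $\X_a^{\op}$ form a convex system in $\X^{\op}$.
\end{lem}
\begin{proof}
The reflection $L_a$ is left adjoint to $P_a$ by (A1). Passing to left adjoints in \eqref{eq:dualS1} gives $L_aL_c\simeq L_{a\circ c}L_c$.
\end{proof}

\subsection{The descent theorem}

\begin{lem}\label{lem:star}
Let $K$ be convex, $C\in\C_K$, and $\D$ stable. If $G:\C_K\to\D$ inverts all arrows $A\le A\circ C$, then $\lim G\to G(C)$ is an equivalence. Dually, if $G:\C_K^{\op}\to\D$ inverts these arrows, then $G(C)\to\colim G$ is an equivalence.
\end{lem}
\begin{proof}
Note that $A\circ C\in\C_K$ by convexity. Let $n(A)$ be the number of $H$ with $A_H\notin\{0,C_H\}$. If $A\le A'$, then $n(A)\le n(A')$, and equality implies $A\circ C=A'\circ C$. Filtering by $n$, we see that $G$ is a finite extension of the functors $G_D$ obtained by restricting $G$ to a nonempty set of the form
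\[
 X_D=\{A\in\C_K\mid A\circ C=D\}
\]
and extending by zero. The set $X_D$ has the largest element $D$, so by assumption $G$ is constant on it. The set $X_C$ consists of the faces $A\le C$. By (P2), the quotient $G_C$ of $G$ has limit $G(C)$.

It remains to show that $\lim G_D=0$ for $D\ne C$. Let $S\ne\emptyset$ be the set of $H$ with $D_H\ne C_H$. For these $H$ we have $D_H\neq0$. For $J\subset S$ put
\[
 K_J=\{a\in K\mid a_H\in\{0,C_H\}\text{ for }H\notin S,\ \ a_H\ne D_H\text{ for }H\in J\}.
\]
This set is convex and contains $C\cap K$, and $\C_{K_J}$ is downward closed in $\C_K$. Let $F_J$ be the constant functor $G(D)$ on $\C_{K_J}$, extended by zero. Since $X_D$ is the complement in $\C_{K_\emptyset}$ of the sets $\C_{K_{\{H\}}}$, the functor $G_D$ is the total fibre of the cube $J\mapsto F_J$. By (P1) and (P2), the cube $J\mapsto\lim F_J$ is constant. It has positive dimension, so its total fibre vanishes.
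\end{proof}

\begin{thm}[Convex descent]\label{thm:descent}
Let $(\X_a)$ be a convex system and let $K$ be a convex subset of its domain.
\begin{enumerate}
\item The subcategory $\X\gen K$ is right admissible, with coreflection
\[
 P_Kx=\colim_{A\in\C_K^{\op}}P_Ax .
\]
\item The functors $P_A$ identify $\X\gen K$ with the limit of the $\X_A$, $A\in\C_K$, along the coreflections.
\item $\X\gen K$ is the colimit in $\St$ of the $\X_A$, $A\in\C_K$, along the inclusions.
\end{enumerate}
\end{thm}
\begin{proof}
The pairs $(x,A)$ with $x\in\X_A$ span a full subcategory of $\X\times\C_K^{\op}$. It is a Cartesian fibration over $\C_K^{\op}$, whose Cartesian edges are the coreflection arrows. The limit in (2) is its category of Cartesian sections \cite[3.3.3.2]{HTT}. Explicitly, these are the functors $s:\C_K^{\op}\to\X$ with $s_A\in\X_A$ such that $s_B\to s_A$ is a coreflection onto $\X_B$ for all $A\le B$.

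Let $\rho(x)$ be the section $(P_Ax)_A$. Maps $s\to\rho(x)$ are the same as maps from $s$ to the constant diagram $x$. Hence $\rho$ has the left adjoint $\lambda(s)=\colim s$, which takes values in $\X\gen K$. Fix $C\in\C_K$. By \eqref{eq:dualS1}, the functor $A\mapsto P_Cs_A$ inverts the arrows $A\le A\circ C$. Lemma~\ref{lem:star} shows that
\[
 s_C=P_Cs_C\longrightarrow\colim_A P_Cs_A=P_C\lambda(s)
\]
is an equivalence. So the unit is invertible, and $\lambda$ is fully faithful. For $x\in\X_C$, the functor $A\mapsto P_Ax$ also inverts these arrows, since $P_Ax\in\X_{A\circ C}$. Lemma~\ref{lem:star} gives $\lambda\rho(x)\simeq x$. The image of $\lambda$ is therefore $\X\gen K$, which proves (1) and (2).

For (3) we may assume $\X=\X\gen K$. Let $\Y=\Fun^{\mathrm{ex}}(\X,\D)$ for a stable category $\D$, and let $\Y_a$ consist of the functors vanishing on $\X_a^\perp$. This subcategory has the coreflection $F\mapsto FP_a$, and the $\Y_a$ form a convex system by \eqref{eq:dualS1}. They generate $\Y$, because $F\simeq\colim_A FP_A$ by (1). Hence $\Y\simeq\lim\Y_A$ by (2). The coreflection $\Y\to\Y_A$ and the restriction $\Y\to\Fun^{\mathrm{ex}}(\X_A,\D)$ are Verdier quotients with the same kernel. We conclude that $\Y\simeq\lim\Fun^{\mathrm{ex}}(\X_A,\D)$.
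\end{proof}

\subsection{Application: Conic schobers}

\begin{prop}\label{prop:conic}
Let $\E$ be a conic schober.
\begin{enumerate}
\item $\E^{\op}$ is a conic schober.
\item For every convex set $K$, the subcategories $\E\gen K$ and $\E\gen K^\perp={}^\perp\E\gen{-K}$ are admissible. The functor $P_K:\E\to\E\gen K$ has fully faithful left and right adjoints, and it restricts to an equivalence $\E\gen{-K}\to\E\gen K$.
\item The germ of $\E$ at every vector $u$ is a conic schober. Thus $\E$ is a schober.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from Lemma~\ref{lem:op}, as \ref{S2} is self-dual. Theorem~\ref{thm:descent}, applied to $\E$ and to $\E^{\op}$, shows that $\E\gen{\pm K}$ is admissible. The equality of orthogonals follows from \ref{S2} by taking intersections. By (A1), this common orthogonal $\mathcal N$ is admissible, $P_K$ is the quotient functor to $\E/\mathcal N$, and its two adjoints have the images $\E\gen{K}$ and $\E\gen{-K}$. This proves (2).

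For (3), admissibility and \ref{S1} are inherited. Let $x\in\E_u$ satisfy $P_{u+\eps v}x=0$, and put $w=-u+\eps v$. The point $u\circ w$ lies in the face of $u+\eps v$, so $P_wx=0$ by Lemma~\ref{lem:collinear}. By \ref{S2}, $x$ lies in ${}^\perp\E_{u-\eps v}$. This is one inclusion in \ref{S2} for the germ. The other follows by applying the same argument to $\E^{\op}$.
\end{proof}

\section{Lax descent for Morse functions}\label{sec:morse}

The axioms of a schober are local. We now show that they imply the global form of \ref{S1}, by building the category of sections one recollement at a time.

\subsection{The Morse decomposition}

Let $\E$ be a schober on a region $U$. Let $\varphi:U\to\RR$ be smooth and strictly convex, with compact sublevel sets. A point $p$ is \emph{critical} if $d\varphi_p$ vanishes along the face of $p$. Each face contains at most one critical point. We list the critical points as $p_1,\dots,p_m$, with nondecreasing values. The next statement is modelled on stratified Morse theory \cite{GM}, and in dimension one it is close to the decomposition of the Fukaya--Seidel category in \cite{KSS}.

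\begin{thm}\label{thm:morse}
There is a tower of restriction functors
\[
 \Gamma(U,\E)=\F_m\to\dots\to\F_1=\E_{p_1}\to\F_0=0
\]
in which $\F_i\to\F_{i-1}$ has kernel $\Phi_{p_i,d\varphi_{p_i}}$ and admits fully faithful left and right adjoints.
\end{thm}
\begin{proof}
For $A\in\C_U$, the function $\varphi$ attains its minimum on $\overline A\cap U$ at a unique point $p(A)$, and this point is critical. Let $\C^i$ be the set of $A$ with $p(A)\in\{p_1,\dots,p_i\}$. If $A\le A'$, then either $p(A')=p(A)$ or $\varphi(p(A'))<\varphi(p(A))$. Hence $\C^i$ is upward closed. Put $\F_i=\lim_{A\in\C^i}\E_A$.

Write $p=p_i$ and $\xi=d\varphi_p$. Let $\C_p^+$ be the upward closed set of faces whose closure contains $p$. These are the faces of the germ at $p$. For $A\in\C_p^+$, convexity shows that $p(A)=p$ if $\xi\ge0$ on $A-p$, and that $\varphi(p(A))<\varphi(p)$ otherwise. Therefore $\C^i=\C^{i-1}\cup\C_p^+$, and $\C^{i-1}\cap\C_p^+$ consists of the faces of the germ that meet the half-space $\{\xi<0\}$. By (P3) and Theorem~\ref{thm:descent},
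\begin{equation}\label{eq:pullback}
 \F_i\simeq\F_{i-1}\times_{\E_p\gen{\xi<0}}\E_p .
\end{equation}
The functor $\E_p\to\E_p\gen{\xi<0}$ has kernel $\Phi_{p,\xi}$, and it has fully faithful adjoints by Proposition~\ref{prop:conic}. These properties pass to its base change by (A2). Finally, $p_1$ is the global minimum, so $d\varphi_{p_1}=0$ and $\F_1=\E_{p_1}$.
\end{proof}

This proves Theorem~\ref{A}(2). In the language of \cite{DHST}, it exhibits $\Gamma(U,\E)$ as an iterated lax limit of categories of vanishing cycles.

\subsection{Application: Fukaya categories}

\begin{thm}\label{thm:global}
Let $\F=\Gamma(U,\E)$. Each evaluation $\F\to\E_c$ has a fully faithful left adjoint $j_c$. The images of these functors form a convex system of admissible subcategories that generate $\F$.
\end{thm}
\begin{proof}
Write $U=\{g_1>0,\dots,g_k>0\}$ and choose a Euclidean norm. The function
\[
 \varphi(x)=|x-c|^2+\sum_j\big(g_j(x)/g_j(c)-\log g_j(x)\big)
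\]
is of the kind considered above and has its minimum at $c$. By Theorem~\ref{thm:morse}, $j_c$ exists and is the composite of the fully faithful left adjoints $\F_{i-1}\to\F_i$.

Call a section $s\in\F_i$ \emph{radial} if $s_A\in\E_{A\circ c}$ for all $A\in\C^i$. Every section in $\F_1$ is radial, since $A\circ c=A$ on $\C^1$. Let $s\in\F_{i-1}$ be radial, with $i\geq 2$, and let $p$ and $\xi$ be as in \eqref{eq:pullback}. The left adjoint extends $s$ by the object
\[
 s_p=\colim s_A\in\E_p,
\]
where $A$ runs over the faces of the germ meeting $\{\xi<0\}$. This half-space contains $c-p$, because $\varphi(c)<\varphi(p)$. As $s$ is radial, Lemma~\ref{lem:star} gives $s_p\simeq s_{p\circ c}\in\E_{p\circ c}$. For $B\in\C_p^+$, axiom \ref{S1} for the germ now gives $s_B=P_Bs_p\in\E_{B\circ c}$. So the extension is radial, and by induction $j_c$ takes values in radial sections.

For $A\le B$, the functor $j_B$ is the restriction of $j_A$ to $\E_B$. The coreflection onto the image of $j_a$ is $s\mapsto j_as_a$. Radiality thus says that the images form a convex system. They generate $\F$, since $\F\gen U$ is right admissible and its right orthogonal is zero.

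By Theorem~\ref{thm:descent}(3), the functors $j_A$ exhibit $\F$ as the colimit of the $\E_A$. Hence $\F^{\op}$ is the colimit for the schober $\E^{\op}$. Applying what we have proved to $\E^{\op}$, we find that the images are left admissible as well.
\end{proof}

From now on we regard each $\E_a$ as a subcategory of $\F$. By Theorem~\ref{thm:descent} and Lemma~\ref{lem:op}, the subcategory $\F\gen K\simeq\Gamma(K,\E)$ is admissible for every convex $K\subset U$. This completes the proof of Theorem~\ref{A}.

\begin{cor}\label{cor:transport}
If $a$ and $b$ lie on the same hyperplanes, then $P_a:\E_b\to\E_a$ is an equivalence.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:collinear}, this functor is a composite of functors $P_{w\circ a}:\E_{w\circ b}\to\E_{w\circ a}$, where $w$ runs over the interior points at which $[b,a]$ crosses a hyperplane. Each of them is an equivalence by Proposition~\ref{prop:conic}(2) for the germ at $w$.
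\end{proof}

\begin{rem}\label{rem:BKS}
Lemma~\ref{lem:collinear} and Corollary~\ref{cor:transport} give the transitivity and invertibility axioms of an $\HH$-schober \cite{BKS}. Conversely, transitivity for the collinear triple $(c,a\circ c,a)$ gives \ref{S1}, and \ref{S2} is the mutation condition of \cite[\S3.4]{SVdB}. In particular, if the spaces $K_0(\E_A)\otimes\mathbb Q$ are finite-dimensional, they define a perverse sheaf by \cite{KS16}.
\end{rem}

\subsection{Application: Direct images}

Let $\E$ be a schober on $V$ and $\F=\Gamma(V,\E)$. For an affine map $g:V'\to V$, the categories $(g^*\E)_v=\E_{g(v)}$ form a schober, directly from the definition. For an affine map $p:V\to W$, put $K_w=p^{-1}(w)$ and
\[
 (p_*\E)_w=\F\gen{K_w}\simeq\Gamma(K_w,\E).
\]
This subcategory is constant on the faces of any arrangement $\Delta$ in $W$ for which all the sets $p(A)$, $A\in\C$, are unions of faces. Such an arrangement exists because these sets are relatively open polyhedra.

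\begin{thm}\label{thm:direct}
The family $p_*\E$ is a schober on $W$, and $\Gamma(W,p_*\E)\simeq\Gamma(V,\E)$. We have $q_*p_*\E\simeq(qp)_*\E$. For a Cartesian square of affine maps with $pg'=gp'$, we have $g^*p_*\E\simeq p'_*g'^*\E$.
\end{thm}
\begin{proof}
All the subcategories are admissible. Suppose that a face $B$ meets $K_{w\circ w'}$ for all small $\eps$. Then $\overline B$ meets $K_w$, since $p(\overline B)$ is closed. Hence $\F\gen{K_{w\circ w'}}\subset\F\gen{K_w}$. Now let $x\in\E_c$ with $c\in K_{w'}$. The object $P_{K_w}x$ is a finite colimit of objects $P_ax\in\E_{a\circ c}$ with $a\in K_w$, and $p(a\circ c)=w\circ w'$. So $p_*\E$ is a convex system in $\F$, and its germs satisfy \ref{S1}.

To check \ref{S2} at $w$, let $x\in\F\gen{K_w}$ lie in $\F\gen{K_{w+\eps v}}^\perp$, and let $y\in\E_c$ with $c\in K_{w-\eps v}$. Both objects lie in $\F\gen{K_w}$, so Theorem~\ref{thm:descent}(2) gives
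\[
 \Hom(x,y)\simeq\lim_{A\in\C_{K_w}}\Hom(P_Ax,P_Ay).
\]
Let $a\in K_w$, put $u=a-c$, and let $\eta>0$ be small. The point $a+\eta u$ lies over $w+\eta\eps v$. Hence $P_ax$ lies in the right orthogonal of $\E_{a+\eta u}$ in $\E_a$. By \ref{S2} at $a$, this is the left orthogonal of $\E_{a-\eta u}=\E_{a\circ c}$, a subcategory containing $P_ay$. Every term of the limit is therefore zero, and $x\in{}^\perp\F\gen{K_{w-\eps v}}$. The reverse inclusion follows by passing to $\E^{\op}$.

By Theorem~\ref{thm:descent}, the sections of a convex system in $\F$ are the subcategory that it generates. So $\Gamma(W,p_*\E)=\F$, and the two sides of each remaining formula are the same family of subcategories of $\F$.
\end{proof}

\begin{lem}\label{lem:disc}
If $p$ is surjective, one may take for $\Delta$ the \emph{discriminant}: the set of hyperplanes of the form $p(Z)$, with $Z$ a flat.
\end{lem}
\begin{proof}
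The affine hulls of $p(A)$ and of the facets of its closure are images of flats. So it suffices to show that each $p(Z)$ is a flat of $\Delta$. The affine functions vanishing on $p(Z)$ are the sums $g_c=\sum_{H\supset Z}c_H\ell_H$ that are constant on the fibres of $p$. The space of such coefficient vectors $c$ is spanned by vectors of minimal support. If $c$ has minimal support $S$ and $g_c\ne0$, then every affine function vanishing on $p(\bigcap_{H\in S}H)$ is a multiple of $g_c$. Hence $\{g_c=0\}$ belongs to $\Delta$.
\end{proof}

\section{The Fourier--Sato transform}\label{sec:fourier}

\subsection{Construction}

Let $\E$ be a conic schober on a vector space $V$. After enlarging $\HH$, we assume that its hyperplanes intersect in $\{0\}$. Every closed face is then spanned by its one-dimensional faces, called rays. Following \cite{FKS}, let $\HH^\vee$ be the arrangement in $V^*$ formed by the annihilators of the rays, and let $\C^\vee$ be its face poset.

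Put $\Phi_\xi=\Phi_{0,\xi}=\E\gen{\xi<0}^\perp$. A face meets $\{\xi<0\}$ if and only if one of its rays does, so $\Phi_\xi$ depends only on the face of $\xi$. By Proposition~\ref{prop:conic}, it is admissible, and
\begin{equation}\label{eq:orth}
 {}^\perp\Phi_\xi=\E\gen{\xi<0},\qquad \Phi_\xi^\perp=\E\gen{\xi>0}.
\end{equation}
We write $R_\xi$ for the coreflection onto $\Phi_\xi$ and $Q_\xi$ for the reflection.

\begin{thm}\label{thm:fourier}
The subcategories $\E^\vee_\xi=\Phi_\xi$ form a conic schober on $(V^*,\HH^\vee)$.
\end{thm}
\begin{proof}
We have $\Phi_0=\E$, and \ref{S2} follows from \eqref{eq:orth}. Let $\xi'=\xi\circ\eta=(1-\eps)\xi+\eps\eta$. A face meeting $\{\xi<0\}$ also meets $\{\xi'<0\}$, so $\Phi_{\xi'}\subset\Phi_\xi$. By Lemma~\ref{lem:op}, it remains to show that $Q_\xi(\Phi_\eta)\subset\Phi_{\xi'}$.

Let $x\in\Phi_\eta$ and consider the exact triangle
\[
 P_{\{\xi'<0\}}x\longrightarrow x\longrightarrow Q_{\xi'}x .
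\]
Its first term is the colimit of the objects $P_Ax$, where $A$ meets $\{\xi'<0\}$. If $P_Ax\ne0$, then $\eta\ge0$ on $A$, so that $A$ meets $\{\xi<0\}$. The first term therefore lies in $\E\gen{\xi<0}={}^\perp\Phi_\xi$. The last term lies in $\Phi_{\xi'}\subset\Phi_\xi$. Hence $Q_\xi x\simeq Q_{\xi'}x\in\Phi_{\xi'}$.
\end{proof}

\begin{rem}
The functor $P_{\{\xi<0\}}$ is a finite colimit of functors $P_A$, so it acts on $K_0(\E)$ by an integral combination of them. It follows that $K_0(\Phi_\xi)$ is the common kernel of the maps $K_0(\E)\to K_0(\E_R)$, where $R$ runs over the rays on which $\xi$ is negative. Up to the sign of $\xi$, this is the formula of \cite[\S\S2,\,4]{FKS} for vanishing cycles and for the hyperbolic stalks of the Fourier--Sato transform.
\end{rem}

\subsection{Inversion}

The following lemma is a cellular form of the usual inversion formula for conic sheaves \cite[\S3.7]{KaS}. Fix $u\ne0$ and put $\Omega=\{\xi\mid\xi(u)>0\}$. The poset $\C_{\{\xi>0\}}$ depends only on the face of $\xi$ and grows with this face. For $\xi\in\Omega$, it contains the face of $u$.

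\begin{lem}\label{lem:inversion}
For every functor $G:\C^{\op}\to\D$ to a stable category, the natural map
\[
 G(u)\longrightarrow\lim_{\xi\in\C^\vee_\Omega}\ \colim_{A\in\C_{\{\xi>0\}}^{\op}}G(A)
\]
is an equivalence.
\end{lem}
\begin{proof}
Both sides are exact in $G$. We may therefore assume that $G$ is left Kan extended from a single face $B$. It then has a constant value $d$ on the faces $A\le B$ and vanishes elsewhere. Let $B^\circ$ be the closed convex cone of covectors that are nonpositive on $B$. The inner colimit is $d$ if $\xi\notin B^\circ$, and $0$ if $\xi\in B^\circ$. By (P2), the right side is the fibre of the restriction map
\[
 \lim_{\C^\vee_\Omega}d\longrightarrow\lim_{\C^\vee_{\Omega\cap B^\circ}}d .
\]
By (P1), this fibre is $d$ if $\Omega\cap B^\circ$ is empty, and $0$ otherwise. By the separation theorem, $\Omega\cap B^\circ$ is empty exactly when $u\in\overline B$. In both cases the map from $G(u)$ is an equivalence.
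\end{proof}

\begin{thm}\label{thm:inversion}
For every conic schober $\E$ and every vector $v$, we have $\E^{\vee\vee}_v=\E_{-v}$ as subcategories of $\E$. Hence the Fourier transform is an equivalence between the categories of all conic schobers on $V$ and on $V^*$. For a linear map $p$ with transpose $p^t$, we have $(p_*\E)^\vee=(p^t)^*\E^\vee$.
\end{thm}
\begin{proof}
The case $v=0$ is clear. Let $u=-v\ne0$. By \eqref{eq:orth},
\[
 \E^{\vee\vee}_v=\bigcap_{\xi(v)<0}\Phi_\xi^\perp=\bigcap_{\xi\in\Omega}\E\gen{\xi>0}.
\]
This intersection contains $\E_u$. Conversely, let $x$ belong to it, and apply Lemma~\ref{lem:inversion} to $G(A)=P_Ax$. By Theorem~\ref{thm:descent}, each inner colimit maps to $x$ by an equivalence. Since $\C^\vee_\Omega$ is contractible, $P_ux\to x$ is an equivalence, so $x\in\E_u$.

A morphism of conic schobers is an exact functor that preserves all $\E_v$ and all $\E_v^\perp$. By \eqref{eq:orth}, it preserves all $\Phi_\xi$ and all $\Phi_\xi^\perp$. So the transform is a functor, and it is an equivalence by the first part. Finally, both sides of the last formula assign to $\eta$ the subcategory $\E\gen{p^t\eta<0}^\perp$.
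\end{proof}

\subsection{Application: Microlocalization}

\begin{thm}\label{thm:micro}
Let $\E$ be a schober on $V$ and let $Z\subset V$ be an affine subspace, with conormal space $Z^\perp\subset\vec V^*$. The subcategories $\Phi_{a,\xi}\subset\Gamma(V,\E)$ form a schober on $Z\times Z^\perp$.
\end{thm}
\begin{proof}
There are finitely many germs of $\E$, so the family is constant on the faces of a product arrangement. Near $(a,\xi)$ it depends only on the germ of $\E$ at $a$. By Proposition~\ref{prop:conic}(3), it suffices to treat the case where $\E$ is conic and $Z$ is linear, and to show that the family is then a conic schober.

Let $u\in Z$ and $\xi\in Z^\perp$. If $\xi(a)<0$, then $\xi(u\circ a)<0$, so Lemma~\ref{lem:collinear} gives
\[
 \Phi_{u,\xi}=\E_u\cap\Phi_\xi .
\]
Since $P_u$ maps $\Phi_\xi$ to $\Phi_{u,\xi}$, it preserves $\Phi_\xi$. By \ref{S1}, it also preserves both orthogonals \eqref{eq:orth}. So $P_u$ commutes with $R_\xi$ and $Q_\xi$ by (A1). The reflection $L_u$ does too, by the same argument for $\E^{\op}$. Consequently $\Phi_{u,\xi}$ is admissible, with coreflection $P_uR_\xi$ and reflection $L_uQ_\xi$.

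By Theorem~\ref{thm:fourier}, $R_\xi$ maps $\Phi_{u',\xi'}$ to $\Phi_{u',\xi\circ\xi'}$, and $P_u$ maps the latter to $\Phi_{u\circ u',\xi\circ\xi'}$. This proves \ref{S1}. We have $\ker R_\xi=\ker Q_{-\xi}$ and $\ker P_u=\ker L_{-u}$. Therefore the functors
\[
 P_uR_\xi\simeq R_\xi P_u,\qquad Q_{-\xi}P_u\simeq P_uQ_{-\xi},\qquad L_{-u}Q_{-\xi}
\]
have the same kernel, which proves \ref{S2}.
\end{proof}

This completes the proof of Theorem~\ref{B}. By Corollary~\ref{cor:transport}, the categories $\Phi_{a,\xi}$ at generic points of $Z\times Z^\perp$ are all equivalent. We denote them by $\Phi(Z)$.

\begin{cor}\label{cor:flats}
The category $\Gamma(V,\E)$ has a semiorthogonal decomposition with one component $\Phi(Z)$ for each flat $Z$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:morse} to $\varphi(x)=|x-c|^2$. Its critical points are the orthogonal projections $p_Z$ of $c$ to the flats. The map $c\mapsto(p_Z,d\varphi_{p_Z})$ is an affine isomorphism $V\to Z\times Z^\perp$. So for generic $c$ the points $p_Z$ are distinct and all these pairs are generic.
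\end{proof}

\section{Schobers on the complex space}\label{sec:complex}

So far a schober has lived on the leaf $V\subset V_\CC$. To spread it over the other leaves we categorify the matrix diagrams of \cite{KS19}, which are the foliated Verdier duals of perverse sheaves \cite[\S5.2]{DHST}.

\subsection{Matrix diagrams}

Let $\vec\C$ be the face poset of the arrangement of linear parts of $\HH$, and let $B_0$ be its smallest element. The cells $A+iB$ of $V_\CC$ are indexed by the pairs $q=(A,B)$ in $\C\times\vec\C$. For such a pair, write $A\circ B$ for the face of $a+\eps b$, where $a\in A$ and $b\in B$. Let $\HH_q$ be the set of $H$ with $A+iB\subset H_\CC$. It is also the set of hyperplanes containing $A\circ B$.

Let $\E$ be a schober on $U$ and let $A\le A'$. By \ref{S1}, the functor $\gamma:\E_A\to\E_{A'}$ maps $\E_{A\circ B}$ to $\E_{A'\circ B}$. So $A\mapsto\E_{A\circ B}$ is a subfunctor of $A\mapsto\E_A$, and it shrinks as $B$ grows. We obtain the \emph{matrix diagram}
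\[
 M_\E:\C_U\times\vec\C^{\,\op}\to\St,\qquad (A,B)\mapsto\E_{A\circ B}.
\]

\begin{lem}\label{lem:matrix}
The functor $\E\mapsto M_\E$ is fully faithful. The diagram $M_\E$ inverts every arrow, in either variable, along which $\HH_q$ does not change.
\end{lem}
\begin{proof}
All $M_\E(-,B)$ are full subfunctors of $M_\E(-,B_0)$. A map of matrix diagrams is therefore a map of the sheaves $M_\E(-,B_0)$ that preserves these subfunctors, which is a morphism of schobers. An arrow as in the statement is sent to an identity if it is in the second variable. If it is in the first, it is sent to $P_{A'\circ B}:\E_{A\circ B}\to\E_{A'\circ B}$, and Corollary~\ref{cor:transport} applies.
\end{proof}

\subsection{The sheaf of schobers}

By (P4), a sheaf of categories on $V_\CC$ that is constant on cells is the same as a functor on $\C\times\vec\C$.

\begin{thm}\label{thm:sheaf}
There is a sheaf of categories $\cS$ on $V_\CC$, constructible for the stratification by complex flats, with stalk $\Sch(V,\HH_q)$ along the cell $q$ and with $\cS(U+i\vec V)\simeq\Sch(U,\HH)$ for every region $U$.
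\end{thm}
\begin{proof}
For $q=(A,B)$, put $N_q=\C_{\ge A}\times(\vec\C_{\ge B})^{\op}$. Forgetting the hyperplanes outside $\HH_q$ defines a map $\pi_q$ from $N_q$ to the poset that indexes matrix diagrams for $\HH_q$. By (P4), each of its two factors is the localization at the arrows that it contracts. Hence $\pi_q$ is a localization, and
\[
 \Sch(V,\HH_q)\longrightarrow\Fun(N_q,\St),\qquad \E\mapsto\pi_q^*M_\E
\]
is fully faithful. Let $\cS(q)$ be its essential image.

We claim that $M_\E|_{N_q}$ belongs to $\cS(q)$ for every $\E\in\Sch(V,\HH)$. For $q'\in N_q$, the set $\HH_{q'}\subset\HH_q$ is determined by $\pi_q(q')$. By Lemma~\ref{lem:matrix}, we can thus write $M_\E|_{N_q}\simeq\pi_q^*M'$. Put $q_1=(A\circ B,B)$, so that $\HH_{q_1}=\HH_q$. The germ $\E'$ of $\E$ along $A\circ B$ is a schober for $\HH_q$, and $M_\E|_{N_{q_1}}=\pi_{q_1}^*M_{\E'}$. The map $\pi_{q_1}$ is the restriction of $\pi_q$ and is a localization as well. Hence $M'\simeq M_{\E'}$, which proves the claim.

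A schober for $\HH_q$ is also one for $\HH$. The claim therefore shows that, for $q\le q'$, restriction along $N_{q'}\subset N_q$ maps $\cS(q)$ to $\cS(q')$. This makes $\cS$ a functor on $\C\times\vec\C$. If $\HH_q=\HH_{q'}$, the restriction corresponds to the identity of $\Sch(V,\HH_q)$. So $\cS$ is locally constant along the complex strata.

The sections over $U+i\vec V$ are the limit of $\cS$ over $\C_U\times\vec\C$, or equivalently over $\C_U\times\{B_0\}$. Evaluation at $B_0$ identifies $\cS(A,B_0)$ with the category of schobers on the open star of $A$, compatibly with restriction. A functor on $\C_U$ is a compatible family of functors on the stars, and the conditions defining schobers and their morphisms are checked on stars. The limit is therefore $\Sch(U,\HH)$.
\end{proof}

\subsection{Application: Moving the hyperplanes}

The category $\Sch$ is defined through the real face poset. Nevertheless, it is unchanged when hyperplanes are translated through a degenerate position and this poset changes.

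\begin{cor}
Let $p:V\to W$ be a surjective affine map with discriminant $\Delta$. For $w\in W$ outside $\Delta$, the categories of schobers on the fibres $p^{-1}(w)$, with the induced arrangements, are stalks of a single local system on $W_\CC\setminus\Delta_\CC$. In particular, they are all equivalent.
\end{cor}
\begin{proof}
Over $W_\CC\setminus\Delta_\CC$, each flat is either disjoint from all fibres or transverse to all of them, and the arrangement at infinity of the fibres is constant. By Thom's isotopy lemma, $p$ is a stratified fibre bundle there (compare \cite{Ran}). Hence the direct image of $\cS$ is locally constant on this connected set. Let $D$ be the chamber of $\Delta$ containing $w$. The stalk at $w$ is the category of sections over the contractible set $D+i\vec W$, which is $\Sch(p^{-1}(D),\HH)$ by Theorem~\ref{thm:sheaf}. Every face meeting $p^{-1}(D)$ meets $p^{-1}(w)$ transversally. So restriction to this fibre identifies the face posets and the conditions on germs.
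\end{proof}

\section{Extension of local systems}\label{sec:extension}

Let $Y=V_\CC\setminus\bigcup_H H_\CC$. A \emph{local system} on a poset is a functor to $\St$ that inverts all arrows.

\subsection{The generic part}

The \emph{Salvetti poset} $\Sal$ consists of the pairs $s=(A,C)$ of a face $A$ and a chamber $C\ge A$. The order is given by $(A,C)\le(A',C')$ if $A\le A'$ and $C'=A'\circ C$. This poset has the homotopy type of $Y$ \cite{Sal}. For a schober $\E$, the subcategories $\E_C\subset\E_A$ and the functors $\gamma$ define a functor on $\Sal$, by \ref{S1}. It is a local system by Corollary~\ref{cor:transport}. We call it the \emph{generic part} of $\E$. It is the part of $M_\E$ that lies over $Y$.

We will use a larger poset. For a pair $t=(C,D)$ of chambers, let $\square_t$ be the set of sign vectors $\sigma$ with $\sigma_H\in\{C_H,D_H\}$ for all $H$. We order it as a cube with initial vertex $C$ and terminal vertex $D$. Let $\T$ be the set of all such pairs, with $(C',D')\le t$ if $C'\le D'$ in $\square_t$. In this case $\square_{(C',D')}$ is a face of $\square_t$. For $s=(A,C)$, put $t(s)=(C^-,C)$, where $C^-\ge A$ is the chamber opposite to $C$ about $A$. This defines a functor $\Sal\to\T^{\op}$.

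\begin{lem}\label{lem:retract}
Every local system on $\Sal$ extends to $\T^{\op}$.
\end{lem}
\begin{proof}
For $t=(C,D)$, choose the equations $\ell_H$ to be positive on $D$. Define an open set $Y_t\subset Y$ by requiring $\ell_H(z)\notin i\RR_{\le0}$ if $H$ separates $C$ and $D$, and $\operatorname{Re}\ell_H(z)>0$ otherwise. If $t'\le t$, then $Y_{t'}\subset Y_t$.

Choose $c\in C$ and $d\in D$. Translation by $i\lambda(d-c)$, with $\lambda\ge0$, preserves $Y_t$. It eventually moves any compact subset into the nonempty convex part of $Y_t$ where $\operatorname{Im}\ell_H>0$ for all separating $H$. So $Y_t$ is weakly contractible.

A point $z\in Y$ in the cell $A+iB$ lies in $Y_{t(s)}$ if and only if $s\le(A,A\circ B)$. These $s$ form a contractible poset. By \cite[A.3.1]{HA}, the composite
\[
 |\Sal|\simeq\operatorname*{hocolim}_{s}Y_{t(s)}\longrightarrow\operatorname*{hocolim}_{t}Y_t\simeq|\T|\longrightarrow Y
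\]
is a weak equivalence. Hence $|\Sal|\to|\T|$ has a left homotopy inverse.
\end{proof}

\subsection{Schobers generated by chambers}

The next criterion produces \ref{S2} from weaker data. In rank one, it is related to the construction of spherical pairs from flops by Bodzenta and Bondal \cite{BB}.

\begin{lem}\label{lem:chambers}
Let $\X$ be a stable category with a subcategory $\X_C$ for each chamber. Assume that
\begin{enumerate}
\item every object of $\X_D$ has a coreflection onto $\X_C$, and $P_C:\X_D\to\X_C$ is an equivalence,
\item $P_CP_Dz\to P_Cz$ is an equivalence whenever $z\in\X_E$ and $D$ lies between $C$ and $E$.
\end{enumerate}
Then the subcategories $\E_A$ generated by the $\X_C$ with $C\ge A$ form a schober.
\end{lem}
\begin{proof}
The assertion concerns germs, so we may assume that $\HH$ is central and $\X=\E_0$. Let $B$ be a face and $y\in\X_C$. The chamber $B\circ C$ lies between $C'$ and $C$ for every chamber $C'\ge B$. By (2), the map $P_{B\circ C}y\to y$ is a coreflection onto $\E_B$. The objects that have a coreflection form a stable subcategory, so $\E_B$ is right admissible. Moreover $P_B(\X_C)=\X_{B\circ C}$, which gives \ref{S1}.

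Next we show that, for $x\in\X$ and $y\in\X_C$, the map
\[
 \Hom(x,y)\longrightarrow\Hom(P_{-C}x,y)
\]
is an equivalence. We may assume $x\in\X_D$. Every chamber lies between $-C$ and $C$, so by (2) neither side changes when $y$ is replaced by $P_Dy$. The assertion then says that $P_{-C}$ is fully faithful on $\X_D$, which holds by (1). Applying this to all $C\ge -B$, we obtain $\E_B^\perp\subset{}^\perp\E_{-B}$.

It follows that $\Hom(x,y)\simeq\Hom(P_Bx,y)$ for all $x\in\X$ and $y\in\E_{-B}$. In particular, $P_B:\E_{-B}\to\E_B$ is fully faithful. It is essentially surjective, since every chamber above $B$ has the form $B\circ C$ with $C\ge-B$. Given $x\in\X$, choose $y\in\E_{-B}$ with $P_Bx\simeq P_By$. The map $P_Bx\to y$ extends to a map $x\to y$, whose fibre lies in $\E_B^\perp\subset{}^\perp\E_{-B}$. So $x\to y$ is a reflection, and $\E_{-B}$ is left admissible. If $x\in{}^\perp\E_{-B}$, then $y=0$ and $x\in\E_B^\perp$. This proves \ref{S2}.
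\end{proof}

\subsection{Gluing cubes}

We need two facts about cubes, which are variants of those in \cite[\S3.5]{DHST}. Let $\square$ be a cube and $\D$ a stable category. For a vertex $\sigma$, let $\D_\sigma\subset\Fun(\square,\D)$ consist of the diagrams supported at $\sigma$. The coreflection $P_\sigma F$ onto $\D_\sigma$ is the total fibre of $F$ on $\square_{\ge\sigma}$, placed at $\sigma$. This has the following consequences.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The functor $P_\sigma:\D_\tau\to\D_\sigma$ is a shift if $\sigma\le\tau$, and zero otherwise. Restriction to a face containing $\sigma$ and $\tau$ preserves mapping spectra from $\D_\sigma$ to $\D_\tau$.
\item\label{C2} If $\sigma\le\tau\le\upsilon$ and $z\in\D_\upsilon$, then $P_\sigma P_\tau z\simeq P_\sigma z$. Indeed, the cofibre of $P_\tau z\to z$ is supported on $\square_{\ge\tau}$ and has total fibre zero there. Its total fibre on $\square_{\ge\sigma}$ is a shift of this.
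\end{enumerate}

\begin{thm}\label{thm:extension}
Every local system of stable categories on $Y$ is the generic part of a schober on $(V,\HH)$.
\end{thm}
\begin{proof}
\emph{Construction of a schober.} Let $\LL$ be a local system on $\T^{\op}$. Put
\[
 \X_t=\Fun(\square_t,\LL_t),\qquad \X=\lim_{t\in\T^{\op}}\X_t,
\]
where the transition functors restrict to faces. For a chamber $C$, let $\X_C\subset\X$ consist of the objects $x$ all of whose components $x_t$ vanish away from the vertex $C$. This is the limit of a diagram that is zero unless $t\ge(C,C)$, and whose transition functors are equivalences on the set of such $t$. By (P2), the projection $\X_C\to(\LL_t)_C$ is an equivalence for every $t\ge(C,C)$.

For $x\in\X_C$ and $y\in\X_D$, we have $\Hom(x,y)=\lim_t\Hom(x_t,y_t)$. By \ref{C1}, the terms vanish unless $t\ge(C,D)$, and the transition maps are equivalences on the set of such $t$. So (P2) gives
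\begin{equation}\label{eq:hom}
 \Hom(x,y)\simeq\Hom(x_t,y_t)\qquad\text{for every }t\ge(C,D).
\end{equation}
Coreflections from $\X_D$ to $\X_C$ therefore exist and can be computed in any such $\X_t$. Condition (1) of Lemma~\ref{lem:chambers} follows from \ref{C1}. Condition (2) follows from \ref{C2}, with $t=(C,E)$. We obtain a schober $\E$ with $\E_C=\X_C$.

\emph{Its generic part.} Any functor on $\Sal$ is canonically equivalent to the functor sending $s$ to its limit over $\Sal_{\ge s}$. For the generic part of $\E$, this limit is the category of diagrams
\[
 y:(\Sal_{\ge s})^{\op}\to\X
\]
with $y(A',C')\in\X_{C'}$ in which all arrows are coreflections. The transition functors are restrictions.

For a stable category $\D$, define $\Theta_s(\D)$ in the same way, with $\Fun(\square_{t(s)},\D)$ in place of $\X$ and $\D_{C'}$ in place of $\X_{C'}$. By \ref{C1}, restriction in both variables makes $\Theta$ a functor $\Sal\times\St\to\St$. By \ref{C2}, evaluation at $s$ is an equivalence $\Theta_s(\D)\simeq\D$, natural in $\D$. Under these equivalences the transition functors become shifts. By \eqref{eq:hom}, the projections $\X\to\X_{t(s)}$ induce a natural equivalence from the generic part of $\E$ to the local system
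\[
 s\longmapsto\Theta_s(\LL_{t(s)}).
\]

\emph{Removing the twist.} Each $\Theta_s$ is an autoequivalence of $\St$, and the transformations $\Theta_s\to\Theta_{s'}$ are invertible. So $(s,\D)\mapsto(s,\Theta_s(\D))$ is an automorphism of the coCartesian fibration $\Sal\times\St\to\Sal$. It induces an autoequivalence of the category of local systems on $\Sal$. Any given local system therefore has the form $s\mapsto\Theta_s(\LL'_s)$. Extend $\LL'$ to a local system $\LL$ on $\T^{\op}$ by Lemma~\ref{lem:retract}. The schober constructed from $\LL$ has the given generic part.
\end{proof}

This completes the proof of Theorem~\ref{C}.

\subsection{Application: The Gauss--Manin connection}

\begin{cor}\label{cor:GM}
Let $p:V\to W$ be a surjective affine map with discriminant $\Delta$, and let $\E$ be a schober on $V$, for instance an extension of a given local system on $Y$. The Fukaya categories $\Gamma(p^{-1}(w),\E)$, for $w\in W$ outside $\Delta$, are stalks of a local system of stable categories on $W_\CC\setminus\Delta_\CC$. Each of them has a semiorthogonal decomposition indexed by the flats of the fibre.
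\end{cor}
\begin{proof}
The local system is the generic part of $p_*\E$, which is a schober on $(W,\Delta)$ by Theorem~\ref{thm:direct} and Lemma~\ref{lem:disc}. The decomposition is Corollary~\ref{cor:flats} for the restriction of $\E$ to the fibre.
\end{proof}

\appendix

\section{Admissible subcategories and posets}\label{app}

A subcategory $\A\subset\X$ is \emph{right admissible} if its inclusion has a right adjoint, the \emph{coreflection}. It is \emph{left admissible} if the inclusion has a left adjoint, the \emph{reflection}, and \emph{admissible} if it has both. We regard these adjoints as endofunctors of $\X$. The orthogonals are $\A^\perp=\{x\mid\Hom(\A,x)=0\}$ and ${}^\perp\A=\{x\mid\Hom(x,\A)=0\}$. A single arrow $x'\to x$ is called a coreflection onto $\A$ if $x'\in\A$ and its cofibre lies in $\A^\perp$. We use the following facts and their duals (see \cite{DKSS} or \cite[Appendix C]{DHST} for background).

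\begin{enumerate}[label=(A\arabic*)]
\item Let $\A$ be right admissible with coreflection $P$. Then $\A^\perp$ is left admissible, with reflection $Q=\operatorname{cof}(P\to\mathrm{id})$, and ${}^\perp(\A^\perp)=\A$. The functor $P$ identifies $\A$ with $\X/\A^\perp$. An exact endofunctor preserving $\A$ and $\A^\perp$ commutes with $P$ and $Q$. If $\A$ also has a reflection $L$, then $L$ is left adjoint to $P$.
\item If $\rho:\mathcal B\to\D$ has a fully faithful left adjoint $\lambda$, and $f:\A\to\D$ is exact, then the projection $\A\times_\D\mathcal B\to\A$ has the fully faithful left adjoint $x\mapsto(x,\lambda fx)$. Its kernel is that of $\rho$.
\end{enumerate}

The facts on posets are as follows.

\begin{enumerate}[label=(P\arabic*)]
\item If $K$ is convex and nonempty, then $\C_K$ is weakly contractible. Indeed, under $K\to\C_K$ the preimage of each principal upward closed set is open, convex and nonempty, so this map is a weak equivalence \cite{McC}.
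\item A diagram on a poset that is terminal outside a downward closed subset $S$ is right Kan extended from $S$, so its limit is the limit over $S$. If $S$ is weakly contractible and all arrows in $S$ are inverted, this limit is the value at any element of $S$.
\item If a poset is the union of two upward closed subsets, a limit over it is the fibre product of the limits over the two subsets, taken over the limit on their intersection.
\item The exit path category of the decomposition of a region into faces is its face poset. So constructible sheaves are functors on this poset, and global sections are limits. Passing to a subarrangement induces the localization of the face poset at the contracted arrows. These are instances of exodromy and of its stability under coarsening (see \cite{HPT} and \cite[\S3.3, \S A.2]{DHST}).
\end{enumerate}

\begin{thebibliography}{BLPW}

\bibitem[BB]{BB} A.~Bodzenta, A.~Bondal, \emph{Flops and spherical functors}, Compos. Math. 158 (2022).

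\bibitem[BKS]{BKS} A.~Bondal, M.~Kapranov, V.~Schechtman, \emph{Perverse schobers and birational geometry}, Selecta Math. 24 (2018); arXiv:1801.08286.

\bibitem[BLPW]{BLPW} T.~Braden, A.~Licata, N.~Proudfoot, B.~Webster, \emph{Gale duality and Koszul duality}, Adv. Math. 225 (2010).

\bibitem[Chr]{Chr} M.~Christ, \emph{Ginzburg algebras of triangulated surfaces and perverse schobers}, Forum Math. Sigma 10 (2022).

\bibitem[CDW]{CDW} M.~Christ, T.~Dyckerhoff, T.~Walde, \emph{Complexes of stable $\infty$-categories}, arXiv:2301.02606.

\bibitem[DHST]{DHST} T.~Dyckerhoff, T.~Heine, S.~Schneider, K.~Tolmachov, \emph{Lax descent and foliated Verdier duality}, arXiv preprint, October 2026.

\bibitem[DKSS]{DKSS} T.~Dyckerhoff, M.~Kapranov, V.~Schechtman, Y.~Soibelman, \emph{Spherical adjunctions of stable $\infty$-categories and the relative S-construction}, arXiv:2106.02873.

\bibitem[DW]{DW} T.~Dyckerhoff, P.~Wedrich, \emph{Perverse schobers of Coxeter type $\mathbb A$}, arXiv:2504.08496.

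\bibitem[EM]{EM} J.~N.~Eberhardt, C.~Mautner, \emph{Koszul duality and determinant formulas for affine hyperplane arrangements}, arXiv:2611.13050.

\bibitem[FKS]{FKS} M.~Finkelberg, M.~Kapranov, V.~Schechtman, \emph{Fourier--Sato transform on hyperplane arrangements}, arXiv:1712.07432.

\bibitem[GHM]{GHM} B.~Gammage, J.~Hilburn, A.~Mazel-Gee, \emph{Perverse schobers and 3d mirror symmetry}, arXiv:2202.06833.

\bibitem[GM]{GM} M.~Goresky, R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[HPT]{HPT} P.~Haine, M.~Porta, J.-B.~Teyssier, \emph{Exodromy beyond conicality}, arXiv:2401.12825.

\bibitem[HLS]{HLS} D.~Halpern-Leistner, I.~Shipman, \emph{Autoequivalences of derived categories via geometric invariant theory}, Adv. Math. 303 (2016).

\bibitem[KS14]{KS14} M.~Kapranov, V.~Schechtman, \emph{Perverse schobers}, arXiv:1411.2772.

\bibitem[KS16]{KS16} M.~Kapranov, V.~Schechtman, \emph{Perverse sheaves over real hyperplane arrangements}, Ann. of Math. 183 (2016).

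\bibitem[KS19]{KS19} M.~Kapranov, V.~Schechtman, \emph{Perverse sheaves over real hyperplane arrangements II}, arXiv:1910.01677.

\bibitem[KSS]{KSS} M.~Kapranov, Y.~Soibelman, L.~Soukhanov, \emph{Perverse schobers and the Algebra of the Infrared}, arXiv:2011.00845.

\bibitem[KaS]{KaS} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[HTT]{HTT} J.~Lurie, \emph{Higher topos theory}, Princeton University Press, 2009.

\bibitem[HA]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[McC]{McC} M.~McCord, \emph{Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. 33 (1966).

\bibitem[Oki]{Oki} Y.~Okitani, \emph{Microlocal perverse schobers and Radon transform}, arXiv:2609.19692.

\bibitem[Ran]{Ran} R.~Randell, \emph{Lattice-isotopic arrangements are topologically isomorphic}, Proc. Amer. Math. Soc. 107 (1989).

\bibitem[Sal]{Sal} M.~Salvetti, \emph{Topology of the complement of real hyperplanes in $\CC^N$}, Invent. Math. 88 (1987).

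\bibitem[Seg]{Seg} E.~Segal, \emph{All autoequivalences are spherical twists}, Int. Math. Res. Not. (2018).

\bibitem[\v SVdB]{SVdB} \v S.~\v Spenko, M.~Van den Bergh, \emph{A class of perverse schobers in geometric invariant theory}, arXiv:1908.04213.

\end{thebibliography}

\end{document}
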